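\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Projections of Cantor sets]{Projections of some Cantor sets, and absolute convergence of singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A standard planar Cantor set with non-increasing linear densities $a_n$ has positive Favard length if and only if $\sum a_n<\infty$, that is, if and only if the Cauchy integral of its natural measure converges absolutely on the set. In most directions its $N$-th generation projects onto a set of length comparable to $1/(a_0+\dots+a_N)$. The same is true for projections onto $m$-planes of homogeneous Cantor sets in $\R^d$. In the self-similar case, which includes the Garnett--Ivanov set, we find the exact asymptotics: the projections obey the limit laws of Kolmogorov and Yaglom for critical branching processes.
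\end{abstract}
\maketitle

\section{Introduction}

This paper determines the size of the typical projection of the Cantor sets on which Cuf\'i, Donaire, Mattila and Verdera \cite{CDMV} studied principal values. We state the planar result first and then pass to more general sets in $\R^d$.

Let $\frac14\le\lambda_n\le\lambda<\frac12$. Start from the unit square and, at step $n$, replace each square by its four corner squares with side $\lambda_n$ times as long. Generation $n$ consists of $4^n$ squares of side $s_n=\lambda_1\cdots\lambda_n$. Let $K$ be the limit set, $\mu$ the measure giving mass $4^{-n}$ to each of these squares, and $a_n=4^{-n}/s_n$ the linear density. The Favard length of a set is the mean length of its orthogonal projections.

\begin{thm}\label{plane}
The Favard length of $K$ is positive if and only if $\sum_n a_n<\infty$.
\end{thm}

At every point $z\in K$ the integral $\int|z-w|^{-1}d\mu(w)$ is comparable to $\sum a_n$. Sufficiency is therefore classical \cite{K}, and the new part is necessity. For random Cantor sets the sharpness of the condition is due to Peres and Solomyak \cite{PS2}; see also \cite{CDD}.

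Theorem \ref{plane} completes a scale of three conditions. If $a_n\to0$, the principal value of the Cauchy integral of $\mu$ exists on a subset of $K$ of dimension at least $1$ \cite{CDMV}. It exists $\mu$ almost everywhere exactly when $\sum a_n^2<\infty$ \cite{CPV,CDMV}, which is also the condition for $K$ to have positive analytic capacity \cite{M4,MTV}. The projections detect the third condition, absolute convergence.

Vitushkin conjectured that analytic capacity and Favard length vanish on the same compact sets. This is false \cite{M1,JM}, and it is not known whether positive Favard length implies positive analytic capacity; see \cite{D}. By Theorem \ref{plane} this implication holds for all the sets $K$ above, and its converse fails for them precisely when $\sum a_n^2<\infty=\sum a_n$.

In $\R^d$ we fix an integer $1\le m<d$ and a constant $A\ge4$. Given numbers $\lambda_n\in[1/A,1/2]$ and finite sets $D_n\subset B(0,A)$, put $s_0=1$, $s_n=\lambda_1\cdots\lambda_n$ and
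$$K=\Big\{\sum_{n\ge1}s_{n-1}w_n:\ w_n\in D_n\Big\}.$$
Let $\mu$ be the law of the sum when the digits $w_n$ are independent and uniformly distributed. The data $(\lambda_{n+i},D_{n+i})_{i\geq1}$ define in the same way a set $K^{(n)}$ and a measure $\mu^{(n)}$. We call $K$ a \emph{homogeneous Cantor set} if, for every $n$,
\begin{enumerate}
\item[(a)] the sets $w+\lambda_nK^{(n)}$, $w\in D_n$, are at mutual distances at least $1/A$;
\item[(b)] $\lambda_n^m\,\#D_n\ge1$.
\end{enumerate}
Condition (b) says that the densities $a_n=(\#D_1\cdots\#D_n)^{-1}s_n^{-m}$ are non-increasing; here $a_0=1$. The corner Cantor sets of \cite{CDMV} with $\alpha=m$ are examples. We write $\pi_V$ for the orthogonal projection onto $V\in G(d,m)$ and $E(r)$ for the closed $r$-neighbourhood of a set $E$.

\begin{thm}\label{order}
For each $\e>0$ there is $C=C(\e,A,d)$ with the following property. For every homogeneous Cantor set $K$ and every $N$,
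$$\frac{C^{-1}}{a_0+\dots+a_N}\le\HH^m\big(\pi_VK(s_N)\big)\le\frac{C}{a_0+\dots+a_N}$$
for all $V\in G(d,m)$ outside a set of measure $\e$. Consequently $\HH^m(\pi_VK)=0$ for almost all $V$ if $\sum a_n=\infty$, and $\HH^m(\pi_VK)>0$ for almost all $V$ otherwise.
\end{thm}

This contains Theorem \ref{plane}. In the self-similar case we can identify the constant and the distribution of the multiplicity.

\begin{thm}\label{law}
Let $K$ be a homogeneous Cantor set with $\lambda_n=\lambda$, $D_n=D$ and $\#D=\lambda^{-m}$. For $x\in V$ set
$$f_{N,V}(x)=\frac{\mu\{z:|\pi_Vz-x|\le\lambda^N\}}{\HH^m(V\cap B(x,\lambda^N))}.$$
For almost every $V$ the limit $g(V)=\lim_N N^{-1}\int_Vf_{N,V}^2\,d\HH^m$ exists, and $0<g(V)<\infty$. As $N\to\infty$, in measure on $G(d,m)$,
\begin{align}
N\,\HH^m\big(\pi_VK(\lambda^N)\big)&\longrightarrow\frac2{g(V)},\label{kolm}\\
N\,\HH^m\{f_{N,V}>yN\}&\longrightarrow\frac2{g(V)}\exp\Big(-\frac{2y}{g(V)}\Big),\qquad y>0.\label{yag}
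\end{align}
\end{thm}

These are the laws of Kolmogorov and Yaglom for a critical branching process of variance $g(V)$; see \cite{AN}. For random Cantor sets the order $1/N$ was found in \cite{PS1}, and sharp results were obtained in \cite{CSS}. For the Garnett--Ivanov set ($\lambda_n=1/4$ in the plane), Mattila \cite{M2} proved the lower bound $c/N$ for the Favard length of generation $N$. The upper bound $N^{-1/6+\e}$ of Nazarov, Peres and Volberg \cite{NPV} was improved to $N^{-1/5+\e}$ by Marshall \cite{Ma}. For general planar digit sets Bond and Volberg \cite{BoV} obtained $\exp(-c\sqrt{\log N})$, and nearly sharp projection bounds for certain deterministic self-similar sets appear in \cite{JMMR}.

Our theorems concern most directions, and the exceptional set cannot be removed: for the Garnett--Ivanov set the mean over all directions is at least $c\log N/N$ \cite{BaV}. The dependence of the upper bound on $\e$ comes from compactness and is not effective. We do not settle the implication from Favard length to analytic capacity for arbitrary compact sets.

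The proof shows that, for most planes, pairs and triples of points have the same projection about as often as they do in a random set. The input is a power saving for the $L^3$ norm of $\widehat\mu$, of the kind found by Tsujii \cite{T}, Cladek and Tao \cite{CT} and Khalil \cite{Kh}. We prove the version we need in section \ref{app}. Pairs are treated in section \ref{pairs} and triples in section \ref{triples}. In section \ref{second} we deduce Theorem \ref{order} by the second moment method and an iteration related to the combinatorial part of \cite{NPV}. In section \ref{limit} we follow the Laplace transform of the projected density through the scales, as in Feller's diffusion approximation for branching processes.

We denote Lebesgue measure by $|\cdot|$. The notation $a\lesssim b$ means $a\le Cb$, with $C$ depending on $A$ and $d$ unless more is allowed, and $a\sim b$ means $a\lesssim b\lesssim a$.

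\section{Pairs of points}\label{pairs}

Fixing the first $n$ digits divides $K$ into a family $\D_n$ of \emph{pieces} $Q=z_Q+s_nK^{(n)}$, each of mass $a_ns_n^m$. The pieces of $\D_{n+1}$ contained in $Q$ are its children, and $Q_n(z)$ is the piece of $\D_n$ containing $z$. By (a) and (b) we have $2\le\#D_n\lesssim1$, $a_{n+1}\sim a_n$ and $\mu(B(z,r))\lesssim r^m$. Two points \emph{split at $n$} if they lie in different children of a piece of $\D_n$. Such points are at distance $\sim s_n$, and the set of such pairs has $\mu\times\mu$ measure $\sim a_ns_n^m$.

Write $z=(x,y)\in\R^m\times\R^{d-m}$ and $p_\theta z=x+\theta y$. Let $\Omega$ be the cube of $m\times(d-m)$ matrices $\theta$ with entries in $[-1,1]$. After a permutation of the coordinates, every $V$ is the orthogonal complement of the kernel of some $p_\theta$ with $\theta\in\Omega$, and $p_\theta$ is $\pi_V$ followed by a linear isomorphism of bounded distortion. So it is enough to prove the theorems for the maps $p_\theta$. All matrices below lie in $2\Omega$.

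For a unit vector $e\in\R^{d-m}$, an \emph{$e$-slice} is an affine space $\{\theta_1+b\otimes e:b\in\R^m\}$. Along it $p_\theta z=p_{\theta_1}z+(e\cdot y)b$. If $|p_\theta z|\le|z|/2$ for some $\theta$, then $|y|\sim|z|$. Slicing in the direction of $y$ gives
\begin{equation}\label{trans}
|\{\theta:|p_\theta z|\le r\}|\lesssim(r/|z|)^m.
\end{equation}

An \emph{$r$-bump} is a function $\psi$ on $\R^m$, supported in $B(0,Cr)$, with $|\psi|\lesssim r^{-m}$ and $|\nabla\psi|\lesssim r^{-m-1}$. If $\int\psi=0$, then $|\widehat\psi(\xi)|\lesssim\min(1,r|\xi|)$.

Let $U_i$ be independent random vectors in $\R^m$ with a common smooth, even, compactly supported density whose Fourier transform is non-negative. Let $\varphi_k$ be the density of $\sum_{i\ge k}s_iU_i$. It is an $s_k$-bump, it is $\gtrsim s_k^{-m}$ on $B(0,cs_k)$, and it is the convolution of $\varphi_{k+1}$ with a probability measure. Also $0\le\widehat\varphi_k\le\widehat\varphi_{k+1}\le1$. For $S\subset K$ put
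$$\rho_{k,S}(x)=\int_S\varphi_k(x-p_\theta z)\,d\mu(z),\qquad\rho_k=\rho_{k,K}.$$
The norms $\|\rho_{k,S}\|_p$ increase with $k$. Averages of the projected measure over balls of radius $Cs_k$ are bounded by a multiple of $\rho_{k-C',S}$; we shall use this without comment. By \eqref{trans},
$$\int\|\rho_N\|_2^2\,d\theta\lesssim a_0+\dots+a_N.$$
Since $\rho_{N+C}$ has integral $1$ and is supported in $p_\theta K(s_N)$, the inequalities of Cauchy--Schwarz and Chebyshev give the lower bound in Theorem \ref{order}.

The following lemma is proved in section \ref{app}.

\begin{lm}\label{fourier}
There is $\e_0\in(0,1)$ such that the functions
$$M_l(\theta)=\int_{\R^m}\big|\widehat{\mu^{(l)}}(\xi,\theta^T\xi)\big|^3(1+|\xi|)^{\e_0}\,d\xi$$
satisfy $\int M_l\,d\theta\lesssim1$ for all $l\ge0$.
\end{lm}

For $H\ge1$ we define
$$G_n=\{\theta\in\Omega:\ M_l(\theta)\le H(1+l-n)^2\text{ for all }l\ge n\}.$$
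Then $|\Omega\setminus G_n|\lesssim1/H$.

\begin{lm}\label{pairlm}
There is $\eta\in(0,1)$ with the following property. If $P,P'\in\D_{n+1}$ are distinct, $0<\delta\le1$, and $\psi$ is a $\delta s_n$-bump with $\int\psi=0$, then
$$\int_{G_n(\sqrt\delta)}\Big|\int_P\int_{P'}\psi\big(p_\theta(z-z')\big)\,d\mu(z')\,d\mu(z)\Big|\,d\theta\lesssim H\delta^\eta\,\frac{\mu(P)\mu(P')}{\dist(P,P')^m}.$$
\end{lm}

\begin{proof}
By \eqref{trans} we may assume that $\delta$ is small. Let $v=\dist(P,P')\gtrsim s_n$ and $R=\delta^{-1/(4m+4)}$, and choose $l$ with $s_l\sim R\delta s_n$. Divide $P$ and $P'$ into pieces of $\D_l$. It is enough to show that, for $|w|\sim v$,
$$\int_{G_n(\sqrt\delta)}\big|\E\,\psi\big(p_\theta w+s_lp_\theta(\zeta-\zeta')\big)\big|\,d\theta\lesssim H\delta^\eta v^{-m},$$
where $\zeta$ and $\zeta'$ are independent with law $\mu^{(l)}$.

The integrand vanishes unless $|p_\theta w|\lesssim s_l$. So we may assume that the $y$-part of $w$ has length $\sim v$, and we slice in its direction. In each slice the integrand is supported in a ball of radius $Cs_l/v\le\sqrt\delta$. If the slice contributes, there is $\theta_0\in G_n$ within $C\sqrt\delta$ of all the points of this ball. Replacing $p_\theta(\zeta-\zeta')$ by $p_{\theta_0}(\zeta-\zeta')$ changes the integral over the slice by at most
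$$C(s_l/v)^m(\delta s_n)^{-m-1}s_l\sqrt\delta\lesssim v^{-m}R^{m+1}\sqrt\delta=v^{-m}\delta^{1/4}.$$
After the replacement the integral is $\lesssim v^{-m}\|\psi*\nu\|_1$, where $\nu$ is the law of $s_lp_{\theta_0}(\zeta-\zeta')$. The function $\psi*\nu$ is supported in $B(0,Cs_l)$. By Cauchy--Schwarz, Plancherel and rescaling,
$$\|\psi*\nu\|_1^2\lesssim\int\min(1,|\xi|/R)^2\,\big|\widehat{\mu^{(l)}}(\xi,\theta_0^T\xi)\big|^4d\xi\le R^{-\e_0}M_l(\theta_0).$$
Finally, $M_l(\theta_0)\lesssim H\log^2(1/\delta)$.
\end{proof}

For $k\ge n$ we measure the overlap created at generation $n$ by
$$g_{n,k}(\theta)=\frac1{a_n}\sum_{Q\in\D_n}\ \sum_{\substack{P\ne P'\\ \text{children of }Q}}\int\rho_{k,P}\,\rho_{k,P'}.$$
This is the function $g_{0,k-n}$ of the set $K^{(n)}$. We have $\int g_{n,k}\,d\theta\lesssim1$ by \eqref{trans}, and
\begin{equation}\label{energy}
\|\rho_N\|_2^2=\sum_{n<N}a_ng_{n,N}+O(a_N).
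\end{equation}
Lemma \ref{pairlm} with $\psi=\varphi_{k+1}*\varphi_{k+1}-\varphi_k*\varphi_k$ gives
\begin{equation}\label{incr}
\int_{G_n(\sqrt\delta)}|g_{n,k+1}-g_{n,k}|\,d\theta\lesssim H\delta^\eta,\qquad\delta=s_k/s_n\le2^{n-k}.
\end{equation}
Hence $g_n=\lim_kg_{n,k}$ exists almost everywhere in $\Omega$. Since $H$ is arbitrary, Chebyshev's inequality yields
\begin{gather}
\big|\big\{\theta\in\Omega:\sup_kg_{n,k}>H^2\big\}\big|\lesssim1/H,\label{sup}\\
\big|\big\{\theta\in\Omega:\sup_{k\ge n+t}|g_{n,k}-g_n|>2^{-\eta t/2}\big\}\big|\lesssim2^{-\eta t/4}.\label{rate}
\end{gather}

\begin{lm}\label{positive}
For each $\e>0$ there is $J=J(\e,A,d)$ such that, for every $n$,
$$\big|\big\{\theta\in\Omega:\max_{n\le i<n+J}g_i(\theta)<1/J\big\}\big|\le\e.$$
\end{lm}

\begin{proof}
We may take $n=0$. Suppose that for each $J$ the assertion fails for some homogeneous Cantor set. Along a subsequence all the $\lambda_i$ and $D_i$ converge, and the limits define a homogeneous Cantor set $K$ with the same constant $A$. Each $g_{i,k}$ converges uniformly along the subsequence, so each $g_i$ converges in measure, by \eqref{rate}. Therefore all the functions $g_i$ of $K$ vanish on a set $B\subset\Omega$ with $|B|\ge\e$.

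Apply \eqref{rate} for all $t\ge t_0(\e)$, and use the trivial bound for $g_{i,N}$ when $N-i<t_0(\e)$. By \eqref{energy}, for each $N$,
$$\|\rho_N\|_2^2\le C(\e)\sum_{i\le N}a_i2^{-\eta(N-i)/2}$$
on a subset of $B$ of measure at least $\e/2$. If $a_i\to0$, this contradicts $\|\rho_N\|_2\gtrsim1$. So $\inf a_i>0$, and $\HH^m(K)<\infty$. As $\|\rho_N\|_2$ increases with $N$, the projection of $\mu$ has an $L^2$ density, and thus $|p_\theta K|>0$, for a set of $\theta$ of positive measure.

The Besicovitch--Federer theorem \cite[Theorem 18.1]{M3} says that a compact set of finite $\HH^m$ measure with this property meets some $m$-dimensional $C^1$ submanifold in positive measure. Near a density point of the intersection, $K$ then contains finite chains of diameter $r$ with steps $o(r)$, as $r\to0$. This is impossible by (a).
\end{proof}

\section{Triples of points}\label{triples}

Let
$$G_n'=\{\theta\in G_n:\ g_{l,k}(\theta)\le H^2(1+l-n)^4\text{ whenever }n\le l\le k\}.$$
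By \eqref{sup}, $|\Omega\setminus G_n'|\lesssim1/H$. In the rest of this section the constants may depend on $H$. We shall prove the following estimate.

\begin{lm}\label{third}
For $n<N$,
$$\int_{G_n'}\Big(\sum_{Q\in\D_n}\|\rho_{N,Q}\|_3^3-\sum_{P\in\D_{n+1}}\|\rho_{N,P}\|_3^3\Big)\,d\theta\lesssim a_n\sum_{i=n}^Na_i.$$
\end{lm}

Fix $n\le n'$ and put $\kappa=s_{n'}/s_n$. Let $(z_1,z_2,z_3)$ have the law $\mu^3$ conditioned on the event that $z_1$ and $z_2$ split at $n'$ and $z_3$ splits from both of them at $n$. (If this event is empty there is nothing to consider.) The vectors
$$W=(z_3-z_1)/s_n,\qquad W'=(z_2-z_1)/s_{n'},\qquad W-\kappa W'$$
all have length $\sim1$.

\begin{lm}\label{triplelm}
For $0<\delta\le1$,
$$\int_{G_n'(\delta)}\PP\big(|p_\theta W|\le\delta,\ |p_\theta W'|\le\delta\big)\,d\theta\lesssim\delta^{2m}.$$
\end{lm}

\begin{proof}
Fix a smooth compactly supported function $\phi\ge0$ on $\R^m$ with $\phi\ge1$ on the unit ball, and write $\phi_\delta=\delta^{-m}\phi(\cdot/\delta)$. Let $\beta=\eta/(4m)$ and
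$$\chi_\delta(\theta)=\big(1-\delta^{\beta-1}\dist(\theta,G_n')\big)_+,\qquad
\tau(\delta)=\int\chi_\delta\;\E\big[\phi_\delta(p_\theta W)\phi_\delta(p_\theta W')\big]\,d\theta.$$
It is enough to show that $\tau(\delta)\lesssim1$. This is trivial for $\delta\sim1$.

\smallskip
\emph{The range $\kappa/2\le\delta\le\sqrt\kappa$.} We may assume that $n'>n$. The point $z_3$ and the first $n'$ digits of $z_1$ determine $W$ up to $O(\kappa)$, and they are independent of $W'$. Hence
$$\E\big[\phi_\delta(p_\theta W)\phi_\delta(p_\theta W')\big]\lesssim g_{n,k}(\theta)\,g_{n',k'}(\theta)$$
for some $k,k'$ with $s_k/s_n\sim s_{k'}/s_{n'}\sim\delta$. Choose $l\le k$ with $s_l/s_n\sim\delta^{1-\beta}$. The support of $\chi_\delta$ lies within $\delta^{1-\beta}$ of $G_n'$, and $n'-n\lesssim\log(1/\delta)$. Counting pairs at relative resolution $C\delta^{1-\beta}$, at a nearby point of $G_n'$, we get on this support
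$$g_{n,l}\lesssim1,\qquad g_{n',k'}\lesssim\delta^{-m\beta}\log^4(2/\delta).$$
Therefore, by \eqref{incr},
$$\tau(\delta)\lesssim\int g_{n',k'}\,d\theta+\delta^{-m\beta}\log^4(2/\delta)\int\chi_\delta\,|g_{n,k}-g_{n,l}|\,d\theta\lesssim1.$$

\smallskip
\emph{The range $\delta\le\kappa$.} We claim that, when $\delta$ is also small,
\begin{equation}\label{rec}
\tau(\delta/2)\le\tau(\delta)+C\delta^{c}\,\tau(\delta')\qquad\text{for some }\delta'\in[\delta,\sqrt\delta].
\end{equation}
Together with the first range this proves the lemma, since $\prod_j(1+C2^{-cj})$ converges.

Let $\gamma=\beta/(4m+2)$ and $r=\delta^{1-\gamma}$. Choose $l,l'$ such that $r_3=s_l/s_n$ and $r_1=s_{l'}/s_{n'}$ are comparable to $r$. Since $\delta\le\kappa$, both $l-n$ and $l'-n$ are $\lesssim\log(1/\delta)$. Condition on the first $l$ digits of $z_3$ and the first $l'$ digits of $z_1$ and $z_2$. Then
$$W=w+r_3\zeta_3-\kappa r_1\zeta_1,\qquad W'=w'+r_1(\zeta_2-\zeta_1),$$
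with $w,w'$ fixed and $\zeta_1,\zeta_2,\zeta_3$ independent, of laws $\mu^{(l')},\mu^{(l')},\mu^{(l)}$. As $\chi_{\delta/2}\le\chi_\delta$, we have to estimate
\begin{equation}\label{diff}
\int\chi_\delta\;\E\big[\phi_{\delta/2}(p_\theta W)\phi_{\delta/2}(p_\theta W')-\phi_\delta(p_\theta W)\phi_\delta(p_\theta W')\big]\,d\theta.
\end{equation}
The integrand vanishes unless $|p_\theta w|+|p_\theta w'|\lesssim r$. If this happens for some $\theta$, the $y$-parts of $w$, $w'$ and $w-\kappa w'$ have length $\sim1$. Choose a unit vector $e$ whose scalar products $t$, $t'$ and $t-\kappa t'$ with these three parts have modulus $\sim1$.

Consider an $e$-slice on which the integrand is not identically zero. There it is supported in a ball of radius $Cr$, and some $\theta_0\in G_n'$ lies within $C\delta^{1-\beta}$ of this ball. Replace $\chi_\delta$ by its value at the centre of the ball, and each $p_\theta\zeta_i$ by $p_{\theta_0}\zeta_i$. The integral over the slice changes by at most
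$$Cr^m\delta^{-2m}\big(r\delta^{\beta-1}+r\delta^{-\beta}\big)\lesssim r^{-m}\delta^{\beta-(2m+1)\gamma}=r^{-m}\delta^{\beta/2}.$$
Now we can integrate along the slice. We have
$$\int\phi_\delta(X+tb)\,\phi_\delta(X'+t'b)\,db=\delta^{-m}\Psi\big((t'X-tX')/\delta\big)$$
for a $1$-bump $\Psi$ that does not depend on $\delta$. So the difference of the two terms in \eqref{diff} produces a $\delta$-bump $\psi$ with integral zero, and the modified integral over the slice is at most
$$\Big|\E\,\psi\Big(x_0+\sum_{i=1}^3\alpha_i\,p_{\theta_0}\zeta_i\Big)\Big|,\qquad
(\alpha_1,\alpha_2,\alpha_3)=\big((t-\kappa t')r_1,\,-tr_1,\,t'r_3\big),$$
for some $x_0\in\R^m$. Each $|\alpha_i|$ is comparable to $r$. Let $\nu_i$ be the law of $p_{\theta_0}\zeta_i$. By Fourier inversion and H\"older's inequality the last expression is at most a constant times
$$\int(\delta|\xi|)^{\e_0}\prod_{i=1}^3|\widehat\nu_i(\alpha_i\xi)|\,d\xi\lesssim r^{-m}\delta^{\gamma\e_0}\big(M_l(\theta_0)+M_{l'}(\theta_0)\big)\lesssim r^{-m}\delta^{c}.$$

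Take $\delta'=C'r$ with $C'$ large. On a ball of radius $r$ in the same slice we have $\chi_{\delta'}\ge1/2$ and $|p_\theta W|,|p_\theta W'|\le\delta'$ for all values of the $\zeta_i$. So this slice contributes $\gtrsim r^{-m}$ to the conditioned version of $\tau(\delta')$. Integrating over the slices and over the conditioning, we obtain \eqref{rec}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{third}]
Expand the cubes as triple integrals with respect to $\mu$. In each triple that does not cancel, one point, say $z_3$, splits from the other two at $n$. The kernel $\int\prod_i\varphi_N(x-p_\theta z_i)\,dx$ is $\lesssim s_N^{-2m}$, and it vanishes unless the three projections are within $Cs_N$ of each other. By \eqref{trans}, the triples with $Q_N(z_1)=Q_N(z_2)$ contribute $\lesssim a_na_N$.

The triples in which $z_1$ and $z_2$ split at $n'<N$ have measure $\lesssim a_ns_n^ma_{n'}s_{n'}^m$. For such a triple the kernel is supported where
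$$|p_\theta W|\le\kappa\delta,\qquad|p_\theta W'|\le\delta,\qquad\delta=Cs_N/s_{n'}.$$
Let $E$ be the set of $\theta\in G_n'$ satisfying these conditions. We claim that $\E|E|\lesssim\kappa^m\delta^{2m}$. For $\delta\sim1$ this is \eqref{trans}. For small $\delta$, slice in the direction of the $y$-part of $W$. A slice that meets $E$ does so in measure $\lesssim(\kappa\delta)^m$, and it meets
$$\{\theta\in G_n'(\delta):\ |p_\theta W|\le C\delta,\ |p_\theta W'|\le C\delta\}$$
in measure $\gtrsim\delta^m$. Thus the claim follows from Lemma \ref{triplelm}. These triples therefore contribute at most a constant times
$$s_N^{-2m}\,a_ns_n^m\,a_{n'}s_{n'}^m\,\kappa^m\delta^{2m}\sim a_na_{n'}.$$
It remains to sum over $n'$.
\end{proof}

\section{The second moment argument}\label{second}

\begin{proof}[Proof of Theorem \ref{order}]
Only the upper bound remains. Let $\Sigma=\sum_{n<N}a_n$, which we may assume to be large. The constants in this proof may depend on $\e$, and we shall exclude a set of $\theta$ of measure at most $3\e$. Put
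$$F_n(\theta)=\sum_{Q\in\D_n}|p_\theta Q(s_N)|,\qquad0\le n\le N.$$
Then $F_n\le F_{n+1}$ and $F_n\lesssim1/a_n$. We have to show that $F_0\lesssim1/\Sigma$.

By the \emph{weight} of a set of indices we mean the sum of the corresponding $a_n$. Call $n$ \emph{active} for $\theta$ if $\theta\in G_n'$ and $g_{n,k}(\theta)\ge1/(2J)$ for all $k\ge n+J'$. By Lemma \ref{positive} and \eqref{rate} we can fix $J$, $J'$ and $H$ so that, for each $n$, one of the indices $n,\dots,n+J-1$ is active except on a set of measure $\e$. We have $a_{n+J}\sim a_n$. So, by Chebyshev's inequality, outside a set of measure $2\e$ the active indices below $N$ have weight at least $c_1\Sigma$, with $c_1>0$.

Attach to the index $n<N$ the point $\sum_{i<n}a_i$ of $[0,\Sigma)$. A \emph{block of order $j\geq 1$} is the set of indices attached to a dyadic subinterval of length $\sigma_j=2^{-j}\Sigma$. If it contains an index with $a_n\le\sigma_j$, its weight is at most $2\sigma_j$.

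Let $B=[n_1,n_2)$ be a block of order $j$ and weight at most $2\sigma_j$. Choose $z$ with law $\mu$, then $x$ with density $\varphi_{n_2}(\cdot-p_\theta z)$, and define
$$X_B=\sum_{n\in B}1_{G_n'}(\theta)\,\big(\rho_{n_2,Q_n(z)}(x)-\rho_{n_2,Q_{n+1}(z)}(x)\big).$$
Then
\begin{equation}\label{first}
0\le X_B\le\rho_{n_2,Q_{n_1}(z)}(x),\qquad\E X_B=\sum_{n\in B}1_{G_n'}\,a_n\,g_{n,n_2}.
\end{equation}
The terms of $X_B$ with index at least $n$ add up to at most $\rho_{n_2,Q_n(z)}(x)$. Omitting the subscript $n_2$ and letting $P$ run over the children of $Q$, we get
\begin{align*}
\E X_B^2&\le2\sum_{n\in B}1_{G_n'}\sum_{Q\in\D_n}\sum_P\int\rho_P(\rho_Q-\rho_P)\rho_Q\\
&\le2\sum_{n\in B}1_{G_n'}\sum_{Q\in\D_n}\int\Big(\rho_Q^3-\sum_P\rho_P^3\Big).
\end{align*}
Lemma \ref{third} now gives $\int\E X_B^2\,d\theta\lesssim\sigma_j^2$.

We discard two kinds of active indices. First we discard those lying in a block, of any order $j$, whose active indices have weight less than $c_1\sigma_j/2$. By looking at the maximal dyadic intervals involved, we see that this removes weight at most $c_1\Sigma/2$. Next we discard those lying in a block $B$ as above with $\E X_B^2>H'j^2\sigma_j^2$. The integral in $\theta$ of the weight so removed is $\lesssim\Sigma/H'$. Fix $H'$ large. Then, outside a further set of measure $\e$, the remaining active indices have weight at least $c_1\Sigma/4$. From now on we fix such a $\theta$.

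Let $t_j=C_1j^2/\sigma_j$, with $C_1$ large. Suppose that $n$ is a remaining index with $t_j\le F_n<t_{j+1}$, and let $B=[n_1,n_2)$ be its block of order $j$. Then $a_n\lesssim1/F_n\le\sigma_j/C_1$. So $B$ has weight at most $2\sigma_j$, and its last $J'$ indices have weight at most $c_1\sigma_j/4$. Hence $\E X_B\gtrsim\sigma_j$ by \eqref{first}, and the Paley--Zygmund inequality gives
$$\PP(X_B\ge c\sigma_j)\ge c/j^2.$$

For $Q\in\D_{n_1}$, call a piece $P\subset Q$ of $\D_{n_2}$ \emph{heavy} if the support of $\rho_{n_2,P}$ meets $\{\rho_{n_2,Q}\ge c\sigma_j\}$. By \eqref{first}, the heavy pieces form a proportion at least $c/j^2$ of $\D_{n_2}$. If $P\subset Q$ is heavy, then $\rho_{n_2-C,Q}\gtrsim\sigma_j$ on $p_\theta P(s_N)$. So the union of these sets, for a given $Q$, has measure $\lesssim\mu(Q)/\sigma_j$. All the pieces of $\D_{n_2}$ are translates of one another, and $F_{n_2}\ge t_j$. Consequently
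$$F_{n_1}\le\frac C{\sigma_j}+\Big(1-\frac c{j^2}\Big)F_{n_2}\le\Big(1-\frac c{2j^2}\Big)F_{n_2}.$$

Since $F_n$ is monotone and $t_{j+1}\le8t_j$, there are $\lesssim j^2$ blocks of this kind. Thus the remaining indices with $t_j\le F_n<t_{j+1}$ have weight $\lesssim j^22^{-j}\Sigma$. For a suitable $j_0=j_0(\e,A,d)$ the sum of these weights over $j\ge j_0$ is less than $c_1\Sigma/4$. So $F_n<t_{j_0}$ for some $n$, and $F_0\lesssim1/\Sigma$.

The last assertion of the theorem follows because $\HH^m(\pi_VK(s_N))$ decreases to $\HH^m(\pi_VK)$.
\end{proof}

\section{The limit law}\label{limit}

We now assume the hypotheses of Theorem \ref{law}. Then $s_n=\lambda^n$ and $a_n=1$, and $g_n=g$, $G_n$ and $G_n'$ do not depend on $n$. By Lemma \ref{positive}, $g>0$ almost everywhere. Let
$$G=\Big\{\theta\in G_0':\ g(\theta)\ge1/H,\ \sum_k|g_{0,k}(\theta)-g(\theta)|\le H\Big\}.$$
As $H\to\infty$ these sets exhaust almost all of $\Omega$. So we fix $H$, allow the constants to depend on it, and work on $G$. The symbol $o(\cdot)$ will refer to convergence in measure on $G$. From \eqref{energy}, the monotonicity of $\widehat\varphi_k$ and Lemma \ref{third} we get, for $1\le k<l$,
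\begin{equation}\label{norms}
\|\rho_k\|_2^2=kg+O(1),\qquad\|\rho_l-\rho_k\|_2^2\lesssim l-k,\qquad\int_G\|\rho_k\|_3^3\,d\theta\lesssim k^2.
\end{equation}

In particular the Fourier transform of the projected measure has bounded $L^2$ norm on each dyadic annulus. If $\varphi_N$ is replaced by the normalized indicator of a centred ellipsoid of size $\sim s_N$, then $\rho_N$ changes by $O(1)$ in $L^2$, by Plancherel. Hence it changes by more than $\e N$ only on a set of measure $O_\e(N^{-2})$. This proves that $g(V)$ exists and corresponds to $g(\theta)$ under the change of coordinates. It also shows that it suffices to prove \eqref{kolm} and \eqref{yag} for $p_\theta$, $\rho_N$ and $g$.

For large $N$ put $T=\lceil\log^2N\rceil$ and $L=T^3$. We move through the scales in steps from $k$ to $k+L$, where $k=N-L,N-2L,\dots,k_0$ and $k_0\sim N^{0.99}$. Sums over $k$ run over these values. At the step $k$ we write
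$$j=k-T^2,\qquad i=j-T,\qquad Z_S=\rho_{k+L,S}-\rho_{k,S},\qquad Z=Z_K.$$
A quantity is \emph{negligible} if it is $O(N^{-p})$ for every $p$.

Let $G^*=G(\lambda^{2L})$. For $P\in\D_j$, self-similarity gives $\|Z_P\|_2^2=\Lambda\mu(P)$, where $\Lambda=\|\rho_{T^2+L}-\rho_{T^2}\|_2^2$. By \eqref{norms}, $\Lambda=gL+o(L)$ uniformly on $G$. Also $\Lambda\lesssim L$ on $G^*$, since moving $\theta$ by $\lambda^{2L}$ changes $\|\rho_{T^2+L}\|_2$ by at most a bounded factor. Moreover
\begin{equation}\label{orth}
\int_{G^*}\sum_{P\ne P'\in\D_j}\Big|\int Z_PZ_{P'}\Big|\,d\theta\lesssim N\lambda^{\eta T^2}.
\end{equation}
Indeed, the kernel
$$(\varphi_{k+L}-\varphi_k)^{*2}=\sum_{l=k}^{k+L-1}(\varphi_{l+1}^{*2}-\varphi_l^{*2})-2\varphi_k*(\varphi_{k+L}-\varphi_k)$$
is a sum of bumps with integral zero, to each of which Lemma \ref{pairlm} applies.

After removing from $G$ a set of measure $o(1)$, we may assume that the integrand in \eqref{orth} is negligible for every $k$ and that $\|\rho_N\|_3^3\le N^3$. For such $\theta$ we have the following lemma.

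\begin{lm}\label{weights}
Let $\omega_P:\R^m\to[0,1]$, $P\in\D_j$, be Lipschitz functions with $|\nabla\omega_P|\lesssim(1+\rho_{i-C})/s_i$. Then, up to a negligible error,
$$\Big\|\sum_P\omega_PZ_P\Big\|_2^2=\Lambda\sum_P\int\omega_P^2\,\rho_{k,P}.$$
\end{lm}

\begin{proof}
For constant $\omega_P$ this is clear. In general, replace $\omega_P$ by its value at a point of $p_\theta P$. On the supports of $Z_P$ and $\rho_{k,P}$ the change is $\lesssim\min(1,\lambda^T(1+\rho_{i-C'}))$. Since $\sum_P|Z_P|\le\rho_k+\rho_{k+L}$, the squared $L^2$ norm of the change in $\sum\omega_PZ_P$ is $\lesssim\lambda^T(\|\rho_N\|_2^2+\|\rho_N\|_3^3)$. This is negligible, and so is the change in the right hand side.
\end{proof}

The next lemma is a Lindeberg condition: large jumps carry a vanishing part of the variance.

\begin{lm}\label{lindeberg}
Let $\Theta(u)=u^2\min(1,|u|/N)$. Then $\sum_k\int\Theta(Z)=o(N)$.
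\end{lm}

\begin{proof}
Let $q=\lfloor N^{0.95}\rfloor$. At the step $k$ let $n$ be the multiple of $q$ with $k-3q<n\le k-2q$, and call the pieces $S\in\D_n$ \emph{clusters}. Two distinct clusters are \emph{close} if they lie in the same piece of $\D_{n-(m+2)L}$, and \emph{distant} otherwise.

\smallskip
\emph{Reduction to few distant clusters.} Put
$$E_S=\{\rho_{i,S}\ge N^{0.9}\},\qquad\omega_S=\big(1-\dist(\cdot,E_S)/s_i\big)_+.$$
Fix $C_0$ large, so that $\rho_{i-C_0,S}\gtrsim N^{0.9}$ within distance $2s_i$ of $E_S$. Let $B$ be the set of points at which either $\rho_{i-C_0}>N^{1.05}$, or $\omega_S\omega_{S'}>0$ for two close clusters. We have $\sum\int\rho_{i-C_0,S}\,\rho_{i-C_0,S'}\lesssim L$, the sum being over close pairs. Together with \eqref{norms} this gives
$$|B(s_i)|\lesssim N^{-1.1}+LN^{-1.8},\qquad\int_{B(s_i)}\rho_k\lesssim N^{-0.05}.$$
Covering the relevant part of the complement of $E_S$ by balls of radius $cs_i$ centred in it, we also get
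$$\sum_S\int_{\R^m\setminus E_S}\rho_{k,S}\lesssim N^{0.9}\sum_S|p_\theta S(s_i)|\le N^{0.9}|p_\theta K(\lambda^q)|.$$
This is $o(1)$ by Theorem \ref{order}. Define
$$Y=\min\big(1,\dist(\cdot,B)/s_i\big)\sum_S\omega_SZ_S.$$
Lemma \ref{weights} shows that $\|Z-Y\|_2^2=o(L)$, uniformly in $k$. Since $\Theta(Z)\lesssim\Theta(Y)+(Z-Y)^2$, it is enough to treat $Y$.

At a point outside $B$ there are $\lesssim N^{0.15}$ clusters with $\omega_S>0$, and they are pairwise distant. If $u_1\ge u_2$ are the two largest values of $|Z_S|$ among them, then $|Y|\le u_1+CN^{0.15}u_2$. So either $|Y|\le2u_1$, or $Y^4\lesssim N^{0.6}u_1^2u_2^2$. Using $\Theta(Y)\le|Y|^3/N\le N^{-0.2}Y^2+N^{-1.8}Y^4$, we obtain
\begin{equation}\label{theta}
\Theta(Y)\lesssim\frac{Y^2}{N^{0.2}}+\frac1N\sum_S|Z_S|^3+\frac{1_{\R^m\setminus B}}{N^{1.2}}\sum_{S,S'\text{ distant}}Z_S^2Z_{S'}^2.
\end{equation}

Integrated in $x$ and summed over $k$, the first term gives $O(N^{0.8})$. For the second, fix $n$ and $S$. We have $\sum_k\|Z_S\|_3^3\lesssim\|\rho_{n+4q,S}\|_3^3$, where $k$ runs over the steps associated with $n$. Indeed, the functions $Z_S$ are obtained from $\rho_{n+4q,S}$ by a convolution operator that is bounded from $L^2$ to $\ell^2(L^2)$ and from $L^\infty$ to $\ell^\infty(L^\infty)$, and we may interpolate. Now $\sum_S\|\rho_{n+4q,S}\|_3^3=\|\rho_{4q}\|_3^3$, and there are $\lesssim N/q$ values of $n$. By \eqref{norms}, the second term gives $O(q)$ in $L^1(G)$.

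For the third term it suffices to prove that, at each step,
\begin{equation}\label{distant}
\int_G\int_{\R^m\setminus B}\ \sum_{S,S'\text{ distant}}Z_S^2Z_{S'}^2\,dx\,d\theta\lesssim L^2N,
\end{equation}
since it then contributes $O(LN^{0.8})$ in $L^1(G)$.

\smallskip
\emph{Proof of \eqref{distant}.} For a piece $Q$, let $c_Q(x,\theta)$ be the number of pieces of $\D_j$ contained in $Q$ whose projection meets $B(x,C_2s_j)$, with $C_2$ large. Put
$$c^*=N^{1.05}\lambda^{-mT},\qquad w_S(x,\theta)=c_S(x,\theta)+\fint_{B(x,s_j)}Z_S^2.$$
Expanding $Z_S$ as a sum of functions $Z_P$, we find that on $G^*$
\begin{equation}\label{local}
w_S\lesssim Lc_S^2,\qquad w_S\lesssim Lc_S+R_S.
\end{equation}
Here $R_S=s_j^{-m}\sum|\int Z_PZ_{P'}|$, the sum being over the pairs $P\ne P'$ counted by $c_S$. By \eqref{orth}, $\int_{G^*}\int\sum_SR_S\lesssim N\lambda^{\eta T^2}$.

Fix distant clusters $S,S'$ for which $Z_SZ_{S'}$ is not identically zero, and let $Q$ be the smallest piece containing both. The $y$-parts $y_S,y_{S'}$ of $z_S,z_{S'}$ differ by a vector $y=y_{S'}-y_S$ with $|y|\sim\operatorname{diam}Q\gtrsim s_{n-(m+2)L}$. For $h,h'\in B(0,s_j)$ consider the translation
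$$\theta^*=\theta+(h-h')\otimes y/|y|^2,\qquad x^*=x+h+(\theta^*-\theta)y_S.$$
It satisfies $x^*-p_{\theta^*}z_S=x+h-p_\theta z_S$ and $x^*-p_{\theta^*}z_{S'}=x+h'-p_\theta z_{S'}$. For the points of $S$ and $S'$ these identities hold up to $O(\lambda^{(m+2)L}s_j)$. Hence
$$|Z_S(x^*,\theta^*)-Z_S(x+h,\theta)|\lesssim\lambda^{L/2}c_S(x,\theta),$$
and similarly for $S'$ and $h'$. For every $z\in Q$ the difference $x-p_\theta z$ changes by $O(s_j)$. So if $\theta^*\in G$ and $x^*$ is outside the set $B$ for $\theta^*$, then $\theta\in G^*$ and $c_Q(x,\theta)\lesssim c^*$. Changing variables and averaging in $h$ and $h'$, we get
$$\int_G\int_{\R^m\setminus B}Z_S^2Z_{S'}^2\lesssim\int_{G^*}\int_{c_Q\le Cc^*}w_Sw_{S'}.$$
By \eqref{local}, $w_Sw_{S'}\lesssim L^2c_Sc_{S'}+LR_Sc_{S'}^2+Lc_SR_{S'}$. Summing over $S,S'$, and over the at most $N$ generations of $Q$, we bound the left side of \eqref{distant} by a constant times
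$$L^2\iint c_K^2\,dx\,d\theta+L(c^*)^2N^2\lambda^{\eta T^2}.$$
The integral is $\lesssim N$ by \eqref{trans}, and the last term is negligible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{law}]
Fix $t>0$ and define
$$b_k=\Big(\frac Nt+\frac{(N-k)g}2\Big)^{-1}\sim\frac1N,\qquad I_k=\int\big(1-e^{-b_k\rho_k}\big).$$
The constants may now depend on $t$. We shall show that $I_N-I_{k_0}=o(1/N)$.

At the step $k$ put $b=b_{k+L}$ and $Z_0=\rho_k-\rho_i$, so that $\|Z_0\|_2\lesssim T$. Taylor's formula gives
$$e^{-b\rho_k}-e^{-b\rho_{k+L}}=be^{-b\rho_i}Z-\frac{b^2}2e^{-b\rho_i}Z^2+O(N^{-2})\big(|Z_0Z|+\Theta(Z)\big).$$
The integral of the first term on the right is negligible. Indeed, $\varphi_{k+L}-\varphi_k$ has integral zero and is supported in $B(0,Cs_k)$, while $|\nabla\rho_i|\lesssim\rho_{i-C}/s_i$. For the second term we use Lemma \ref{weights} with $\omega_P=e^{-b\rho_i/2}$, together with $b\int|Z_0|\rho_k\lesssim T/\sqrt N$. This gives
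$$\int e^{-b\rho_i}Z^2=gL\int\rho_ke^{-b\rho_k}+o(L).$$
On the other hand $b-b_k=bb_kgL/2$, and so
$$\int\big(e^{-b_k\rho_k}-e^{-b\rho_k}\big)=\frac{b^2}2\,gL\Big(\int\rho_ke^{-b\rho_k}+O(L/N)\Big).$$
The main terms cancel. Since $\int|Z_0Z|\lesssim T\sqrt L=o(L)$, we are left with
$$N^2|I_{k+L}-I_k|\lesssim o(L)+\int\Theta(Z),$$
uniformly in $k$. Lemma \ref{lindeberg} now gives $I_N-I_{k_0}=o(1/N)$.

By \eqref{norms}, $I_{k_0}=b_{k_0}+O(k_0/N^2)$. Therefore, in measure,
$$N\int\big(1-e^{-t\rho_N/N}\big)\longrightarrow\frac t{1+tg/2}=\int_0^\infty(1-e^{-ty})\,\frac4{g^2}\,e^{-2y/g}\,dy.$$
Every subsequence has a further subsequence along which this holds for almost every $\theta$ and all rational $t$. Both sides are concave in $t$, so their derivatives converge too. The derivative of the left side is the Laplace transform of the distribution of $\rho_N/N$ under the probability measure $\rho_N\,dx$. This distribution thus converges weakly to $4yg^{-2}e^{-2y/g}\,dy$. Integrating $1/y$ over a half-line, we obtain \eqref{yag}.

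The support of $\rho_{N+C}$ is contained in $p_\theta K(\lambda^N)$. So \eqref{yag}, with $y\to0$, gives the lower bound in \eqref{kolm}. For the upper bound fix small $\delta,y>0$ and let $N'=\lfloor(1-\delta)N\rfloor$. Consider the pieces $Q\in\D_{N'+C}$ for which $p_\theta Q(\lambda^N)$ meets $\{\rho_{N'}\le yN'\}$. If $C$ is large, a covering by balls of radius $cs_{N'}$ shows that their total mass is $\lesssim yN'|p_\theta K(\lambda^{N'})|$. By self-similarity,
$$|p_\theta K(\lambda^N)|\le|\{\rho_{N'}>yN'\}|+C'yN'\,|p_\theta K(\lambda^{N'})|\,|p_\theta K(\lambda^{N-N'-C})|.$$
By Theorem \ref{order}, outside a set of measure $\e$ the last term is at most $C(\e)y/(\delta N)$. Multiply by $N$, use \eqref{yag}, and let $N\to\infty$, $y\to0$, $\delta\to0$ and $\e\to0$, in this order. This proves \eqref{kolm}.
\end{proof}

\section{Appendix: a lemma on Fourier transforms}\label{app}

The saving in Lemma \ref{fourier} comes from the gaps of $K$: a sum of many independent differences of points of $K$ falls into a gap with overwhelming probability.

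\begin{lm}\label{gaps}
There are an integer $q$ and $c>0$, depending only on $A$ and $d$, with the following property. Let $X=\sum_{i=1}^q(\zeta_i-\zeta_i')$, where the $2q$ points are independent with law $\mu$. Then
$$\PP\big(w+X\in K(r)\big)\lesssim r^c,\qquad w\in\R^d,\quad0<r\le1.$$
\end{lm}

\begin{proof}
Each $K^{(n)}$ has diameter at most $4A$. Taking two points that split at a suitable fixed generation, we find $h_n\in K^{(n)}-K^{(n)}$ with $1\lesssim|h_n|\le1/(4A)$. Fix $q$ so that $q|h_n|>5A$ for all $n$.

Let $X_n$ be the part of $X$ that comes from the first $n$ digits, so that $|X-X_n|\le4qAs_n$. Let $B_n$ be the event
$$\dist(w+X_n,K)\le(4qA+1)s_n.$$
If $w+X\in K(s_N)$, then $B_n$ occurs for every $n\le N$.

Given the first $n$ digits of all the points, each of the vectors
$$w+X_n+js_nh_n,\qquad0\le j\le q,$$
is a possible value of $w+X$. One of them is at distance at least $s_n/(4A)$ from $K$. Otherwise the nearest points of $K$ would form a chain with steps less than $s_n/A$. By (a) this chain would lie in a single piece of $\D_n$, and its diameter is too large for that.

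Fix $b$ large. With conditional probability at least $c_0>0$, the next $b$ digits of the $2q$ points agree with those producing this value, and then $B_{n+b}$ fails. Hence $\PP(B_b\cap B_{2b}\cap\dots\cap B_{lb})\le(1-c_0)^l$. Since $s_N\ge A^{-N}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{fourier}]
Each $K^{(l)}$ is a homogeneous Cantor set with the same constant, so we may take $l=0$. For a random vector $Y$ with non-negative characteristic function $\Gamma$ one has
$$\int_{|\xi|\le R}\Gamma\lesssim R^d\,\PP(|Y|\le1/R),$$
as one sees by testing against a bump with non-negative Fourier transform. Apply this to $\zeta-\zeta'$ and to $X+\zeta-\zeta'$, where $\zeta$ and $\zeta'$ are two further independent points with law $\mu$. The bound $\mu(B(z,r))\lesssim r^m$ and Lemma \ref{gaps} give, for $R\ge1$,
$$\int_{|\xi|\le R}|\widehat\mu|^2\lesssim R^{d-m},\qquad\int_{|\xi|\le R}|\widehat\mu|^{2q+2}\lesssim R^{d-m-c}.$$
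By H\"older's inequality, $\int_{|\xi|\le R}|\widehat\mu|^3\lesssim R^{d-m-c/(2q)}$.

For $\xi\in\R^m$ with $|\xi|\sim R$, the image of $d\theta$ under $\theta\mapsto\theta^T\xi$ is supported in $B(0,CR)$ and has density $\lesssim R^{m-d}$. Therefore
$$\int\int_{R\le|\xi|\le2R}|\widehat\mu(\xi,\theta^T\xi)|^3\,d\xi\,d\theta\lesssim R^{-c/(2q)}.$$
Summing over dyadic $R$ proves the lemma with $\e_0=c/(4q)$.
\end{proof}

\begin{thebibliography}{CDMV}

\bibitem[AN]{AN} K. B. Athreya and P. E. Ney, \emph{Branching Processes}, Springer, 1972.

\bibitem[BaV]{BaV} M. Bateman and A. Volberg, An estimate from below for the Buffon needle probability of the four-corner Cantor set, Math. Res. Lett. 17 (2010), 959--967.

\bibitem[BoV]{BoV} M. Bond and A. Volberg, Buffon's needle landing near Besicovitch irregular self-similar sets, Indiana Univ. Math. J. 61 (2012), 2085--2109.

\bibitem[CDD]{CDD} A. Chang, D. D\c{a}browski and G. Del Nin, Favard length of non-homogeneous random disc-like Cantor sets, arXiv:2609.33557.

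\bibitem[CSS]{CSS} A. Chang, P. Shmerkin and V. Suomala, Sharp Favard length of random Cantor sets, arXiv:2512.17753.

\bibitem[CT]{CT} L. Cladek and T. Tao, Additive energy of regular measures in one and higher dimensions, and the fractal uncertainty principle, arXiv:2012.02747.

\bibitem[CDMV]{CDMV} J. Cuf\'i, J. J. Donaire, P. Mattila and J. Verdera, Existence of principal values of some singular integrals on Cantor sets, and Hausdorff dimension, arXiv:2306.05015.

\bibitem[CPV]{CPV} J. Cuf\'i, A. C. Ponce and J. Verdera, The precise representative for the gradient of the Riesz potential of a finite measure, arXiv:2006.11046.

\bibitem[D]{D} D. D\c{a}browski, Favard length and quantitative rectifiability, arXiv:2408.03919.

\bibitem[JMMR]{JMMR} K. Jia, L. Mangiapanello, C. Marshall and V. Risner, Nearly sharp uniform projection bounds and superlinear Vitushkin inequalities for deterministic self-similar sets, arXiv:2610.22908.

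\bibitem[JM]{JM} P. W. Jones and T. Murai, Positive analytic capacity but zero Buffon needle probability, Pacific J. Math. 133 (1988), 99--114.

\bibitem[K]{K} R. Kaufman, On Hausdorff dimension of projections, Mathematika 15 (1968), 153--155.

\bibitem[Kh]{Kh} O. Khalil, Exponential mixing via additive combinatorics, arXiv:2305.00527.

\bibitem[Ma]{Ma} C. Marshall, Improved power laws for the Favard length problem in all dimensions, arXiv:2509.02882.

\bibitem[MTV]{MTV} J. Mateu, X. Tolsa and J. Verdera, The planar Cantor sets of zero analytic capacity and the local $T(b)$-theorem, J. Amer. Math. Soc. 16 (2003), 19--28.

\bibitem[M1]{M1} P. Mattila, Smooth maps, null-sets for integralgeometric measure and analytic capacity, Ann. of Math. 123 (1986), 303--309.

\bibitem[M2]{M2} P. Mattila, Orthogonal projections, Riesz capacities, and Minkowski content, Indiana Univ. Math. J. 39 (1990), 185--198.

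\bibitem[M3]{M3} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem[M4]{M4} P. Mattila, On the analytic capacity and curvature of some Cantor sets with non-$\sigma$-finite length, Publ. Mat. 40 (1996), 195--204.

\bibitem[NPV]{NPV} F. Nazarov, Y. Peres and A. Volberg, The power law for the Buffon needle probability of the four-corner Cantor set, Algebra i Analiz 22 (2010), 82--97.

\bibitem[PS1]{PS1} Y. Peres and B. Solomyak, How likely is Buffon's needle to fall near a planar Cantor set?, Pacific J. Math. 204 (2002), 473--496.

\bibitem[PS2]{PS2} Y. Peres and B. Solomyak, The sharp Hausdorff measure condition for length of projections, Proc. Amer. Math. Soc. 133 (2005), 3371--3379.

\bibitem[T]{T} M. Tsujii, On the Fourier transforms of self-similar measures, Dyn. Syst. 30 (2015), 468--484.

\end{thebibliography}

\end{document}
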